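\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\title[Entropy and the Liouville Property of Subgroups]{Asymptotic Entropy and the Liouville Property of Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider symmetric, finitely supported, generating random walks on groups. We construct a group $G$ with four generators on which every such walk has asymptotic entropy zero, and a subgroup $H$ with three generators on which every such walk has positive asymptotic entropy. Hence the Liouville property is not inherited by finitely generated subgroups, whichever generating sets one chooses. Both groups consist of affine maps of one vector space. We control their entropy by a rate of escape, measured by the dimension of a linear span.
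\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group. Call a probability measure $\nu$ on $\Gamma$ \textit{admissible} if it is symmetric and its support is a finite generating set. Writing $\Ent$ for the Shannon entropy, the \textit{asymptotic entropy} of $\nu$ is $h(\nu)=\lim_n \Ent(\nu^{*n})/n$. By the entropy criterion of Avez \cite{avez}, Derriennic \cite{derriennic} and Kaimanovich and Vershik \cite{kv}, it vanishes if and only if all bounded $\nu$-harmonic functions are constant. In that case $\nu$ is said to have the \textit{Liouville property}. This paper deals with the question whether the Liouville property passes from a group to its finitely generated subgroups. We show that it does not.
\par
We first recall some background. The Liouville property lies between subexponential growth and amenability, and both of these are inherited by subgroups. Peres and Zheng \cite{pz} showed that it follows from a sufficiently slow decay of the return probabilities, and by Pittet and Saloff-Coste \cite{psc} this condition is inherited as well. Erschler and Frisch \cite{ef} characterised the Liouville property for linear groups of positive characteristic. Measures with infinite support behave differently: every countable amenable group carries a Liouville measure (Rosenblatt \cite{rosenblatt}, \cite{kv}), and Forghani and Frisch \cite{ff} showed that convex combinations of such measures need not be Liouville. For admissible measures, the subgroup question is a well-known companion of the stability problem, which asks whether the Liouville property depends on the measure; see \cite{aamv,ef,gournay} for background. We know of no example in the literature of a Liouville Cayley graph of a group together with a non-Liouville Cayley graph of a subgroup.
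\par
Our approach has a parallel in the method of Gilch \cite{gilch} for free products. Building on Benjamini and Peres \cite{bp} (see also \cite{bhm}), he determines the entropy by identifying it with the rate of escape for a suitable length function, and this length is a sum over the blocks of a word. We also use a rate of escape to control the entropy. The free product $F=F_0*\Z$, with $F_0$ free of rank two, will act on a vector space, and the dimension spanned along a trajectory takes the place of Gilch's length. The main observation is that tensor products give a length in which the blocks are combined in the $\ell^2$ sense. A word in $F_0$ is a single block and keeps its full length. A random word in $F$ spreads its blocks over $m$ tensor factors and loses a factor $\sqrt m$. We insert infinitely many such modules one after the other.
\par
Several other ingredients have predecessors. The lower bound for the entropy is the lamplighter argument of \cite{kv}, and spans in modules are used for upper bounds in \cite{ef}. Slowing down a walk by a wreath recursion is an idea from Bartholdi and Vir\'ag \cite{bv}, Kotowski and Vir\'ag \cite{kotowski} and Tamuz and Zheng \cite{tz}. Lemma \ref{lem:trunc} is a linear analogue of M.~Hall's theorem; compare \cite{rr}. Tensor induction is classical, and the random choice in Section \ref{sec:step} is a random coding argument.
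\par
The main result is Theorem \ref{thm:main}: there are finitely generated groups $H<G$ such that \textit{every} admissible measure on $G$ has the Liouville property, while \textit{no} admissible measure on $H$ has it. So the failure cannot be blamed on a choice of generators. In geometric terms, simple random walk has zero speed on all Cayley graphs of $G$ and positive speed on all Cayley graphs of $H$ (Corollary \ref{cor:speed}).
\par
Section \ref{sec:prelim} introduces the walks and the operations on modules. Section \ref{sec:entropy} relates entropy to a rate of escape. Section \ref{sec:slow} contains the estimates for slowed-down walks, and Section \ref{sec:tensor} those for the tensor modules. They are combined into an induction step in Section \ref{sec:step}, and the groups are constructed in Section \ref{sec:groups}.

\section{Random Walks and Modules}\label{sec:prelim}

\subsection{The Free Group and its Random Walks}
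Let $F$ be the free group on $S=\{a,b,c\}$ and $F_0=\langle a,b\rangle$. We identify $F$ with its Cayley tree, whose oriented edges are the pairs $(g,gs)$ with $s\in S$. We write $|g|$ for the word length, $B_r$ for the ball of radius $r$ around $1$, and $[g,h]$ for the geodesic from $g$ to $h$. A \textit{subtree} is a connected set of vertices.
\par
For $k\geq 7$, let $\calP_k$ be the set of symmetric probability measures on $B_k$ which give mass at least $1/k$ to each element of $B_1$. Let $\calQ_k$ be the set of symmetric probability measures on $B_k\cap F_0$ which give mass at least $1/k$ to each element of $B_1\cap F_0$. These sets are compact and increase with $k$. The right random walk with step distribution $\mu$, started at $Z_0=1$, is denoted by $(Z_n)$, and $\calR_n:=\{Z_0,\dots,Z_{n-1}\}$.

\subsection{Modules}
Let $K$ be the field with three elements. A \textit{module} is a left $KF$-module. Dimensions are taken over $K$. For a subspace $V$ and $T\subseteq F$ we put $TV:=\sum_{g\in T}gV$.
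\par
Given modules $W,Q$ and linear maps $\omega_s:W\to Q$, $s\in S$, the rule $s(w,q)=(sw,\,sq+\omega_s(w))$ makes $W\oplus Q$ a module with submodule $Q$. Induction on $|h|$ gives
\begin{equation}\label{eq:ext}
h(w,0)=\Bigl(hw,\ \sum_{(g,gs)\subseteq[1,h]}\pm\, g\,\omega_s\bigl((gs)^{-1}hw\bigr)\Bigr),
\end{equation}
where the sign is $+$ if the geodesic crosses the edge from $g$ to $gs$.

\begin{Lemma}\label{lem:trunc}
Let $V$ be a finite-dimensional subspace of a module $A$, and let $\rho\geq1$. Then there are a module $\hat A$ and a finite-dimensional subspace $\hat V$ such that:
\begin{enumerate}
\item $\hat A$ has a submodule of finite codimension which is free of finite rank;
\item $\dim T\hat V\geq\dim TV$ for all finite $T$, with equality if $T\subseteq B_\rho$;
\item $\dim(T\hat V\cap T'\hat V)$ is bounded over all pairs of subtrees $T,T'$ with exactly one common vertex.
\end{enumerate}
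\end{Lemma}
\begin{proof}
Put $W=B_\rho V$ and $W_s=W\cap s^{-1}W$. Extend the restriction of $s$ to $W_s$ to a linear automorphism $\bar s$ of $W$. The maps $\bar s$ make $W$ a module. Let $Q=KF\otimes\bigoplus_s W/W_s$ and $\omega_s(w)=1\otimes(w+W_s)$, and set $\hat A=W\oplus Q$, $\hat V=V\oplus0$. Then (1) holds.
\par
If $w$ and $sw$ both lie in $W$, then $s(w,0)=(sw,0)$. Hence $g(v,0)=(gv,0)$ for $g\in B_\rho$ and $v\in V$. Moreover, $(w,0)\mapsto w$ and $\omega_s(w)\mapsto sw-\bar sw$ define a homomorphism $\hat A\to A$. This proves (2).
\par
For (3) we may translate the common vertex to $1$. By (\ref{eq:ext}), $T\hat V$ lies in the sum of $W$ and the summands $g\otimes W/W_s$ indexed by the edges $(g,gs)$ of $T$. As $T$ and $T'$ share no edge, the intersection lies in $W$.
\end{proof}

\subsection{Frames}
A \textit{frame} is a finite right $F$-set $X$ with a map $\beta:X\times F\to F$ satisfying $\beta(x,gh)=\beta(x,g)\beta(xg,h)$. We use the letter $\beta$ for all frames. The group $F$ acts on $F\times X$ by $(\gamma,x)g=(\gamma\beta(x,g),xg)$. For a module $M$, the space $M^X$ is a module under $(gf)(x)=\beta(x,g)f(xg)$, and
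\begin{equation}\label{eq:induced}
T(V^X)=\prod_{x\in X}\beta(x,T)V .
\end{equation}
A homomorphism $\phi:M\to M'$ induces $\phi^X:M^X\to M'^X$. The \textit{product} $X\circ X'$ of two frames is the set $X\times X'$ with
$$
(x,x')g=\bigl(xg,\,x'\beta(x,g)\bigr),\qquad \beta\bigl((x,x'),g\bigr)=\beta\bigl(x',\beta(x,g)\bigr).
$$
Then $(M^{X'})^X=M^{X\circ X'}$.
\par
For $R\geq1$, let $\T_R$ be the Cayley tree with every edge subdivided into $R$ edges of the same label and orientation. Let $s\in S$ act on the right by moving each vertex along its outgoing $s$-edge, and by fixing the vertices which have none. This commutes with the free left action of $F$. Let $\Delta_R$ consist of the vertex $1$ and the interior points of the three edges $(1,s)$. Then $\T_R=F\times\Delta_R$, so $\Delta_R$ is a frame with $3R-2$ points. Note that $X\circ\Delta_1=X$. A \textit{tower} is a finite product of frames $\Delta_R$.

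\begin{Lemma}\label{lem:tower}
Let $X$ be a tower. Then $|\beta(x,g)|\leq|g|$, and $F$ is transitive on $F\times X$. Furthermore, $\beta(X,F_0)\subseteq F_0$, and $X$ splits into $F_0$-invariant sets $X^+$ and $X^0$ such that $F_0$ is transitive on $F_0\times X^+$ and $\beta(X^0,F_0)\subseteq\{1\}$. We have $|\Delta_R^+|=2R-1$ and $(X\circ\Delta_R)^+=X^+\times\Delta_R^+$.
\end{Lemma}
\begin{proof}
For $\Delta_R$ this is clear, with $\Delta_R^0$ the set of interior points of the edge $(1,c)$. Transitivity on $F\times X$ says that $X$ is transitive and that $\beta(x,\cdot)$ maps the stabiliser of $x$ onto $F$, and similarly for $F_0$. Hence all properties pass to products.
\end{proof}
In particular, $\beta(x,\cdot)$ maps subtrees to subtrees, and $\beta(x,[1,g])\supseteq[1,\beta(x,g)]$.

\section{Entropy and the Rate of Escape}\label{sec:entropy}

\subsection{Rate of Escape w.r.t. the Span}
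Let $V$ be a finite-dimensional subspace of a module $M$, and let $\mu$ be finitely supported. We take $\dim\calR_nV$ as the length of the trajectory. Its expected increment $d_n=\E[\dim\calR_{n+1}V-\dim\calR_nV]$ is the expected dimension of $V$ modulo $Z_n^{-1}\calR_nV$. Reversing time shows that $d_n$ is non-increasing. So the quotients $\frac1n\E\dim\calR_nV$ are non-increasing too, and we can define
\begin{equation}\label{eq:rate}
\ell_\mu(M,V):=\inf_n d_n=\inf_n\frac1n\,\E\dim\calR_nV .
\end{equation}
For a submodule $J$ we denote the image of $V$ in $M/J$ again by $V$. The \textit{loss}
\begin{equation}\label{eq:loss}
\ell_\mu(M,V)-\ell_\mu(M/J,V)=\lim_{n\to\infty}\frac1n\,\E\dim(J\cap\calR_nV)
\end{equation}
is non-decreasing in $V$, as is $\ell_\mu(M,V)$.

\begin{Lemma}\label{lem:transfer}
Let $N\subseteq M$ be a submodule with a finite-dimensional linear complement $D$. For every $k$ and every finite-dimensional $V\subseteq M$ there is a finite-dimensional $V^*\subseteq N$ such that $\calR_nV\subseteq D\oplus\calR_nV^*$ for all paths with steps in $B_k$. Consequently, for $\mu$ supported in $B_k$ and any submodule $J\subseteq N$, we have $\ell_\mu(M/J,V)\leq\ell_\mu(N/J,V^*)$, and the loss on $V$ is at most the loss on $V^*$.
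\end{Lemma}
\begin{proof}
Choose $V^*$ with $V+B_kD\subseteq D\oplus V^*$. Then $Z_{t+1}D$ and $Z_tV$ lie in $Z_tD+Z_tV^*$, and the inclusion follows by induction. For the last claim, note that $J\cap(D\oplus\calR_nV^*)=J\cap\calR_nV^*$.
\end{proof}
The same statement holds for $KF_0$-modules and paths in $F_0$.

\subsection{Asymptotic Entropy}
Let $\nu$ be a finitely supported probability measure on the group of affine bijections of $M$, with random walk $(g_n)$. A finitely supported $\mu$ on $F$ is a \textit{lift} of $\nu$ if its image in $GL(M)$ is the law of the linear part under $\nu$. We then couple the increments of the two walks, so that $Z_n$ acts as the linear part of $g_n$.

\begin{Prop}\label{prop:lower}
Let $\mu$ be a lift of $\nu$ with $\ell_\mu(M,V)>0$. If some power $\nu^{*T}$ charges all translations by vectors of $V$, then $h(\nu)>0$.
\end{Prop}
\begin{proof}
Cut the increments into blocks of length $T$. There is $\kappa>0$ such that we can mark the blocks independently with probability $\kappa$, in such a way that the product of a marked block is a uniform translation by a vector of $V$. Condition on the marks and on the products of the unmarked blocks. Then $g_{nT}(0)$ is uniform on a coset of $\sum Z_{iT}V$, where $i<n$ runs through the marked blocks. The dimension of this space is at least the sum of $\dim\calR_{iT+1}V-\dim\calR_{iT}V$ over the same $i$. The mark of the block starting at time $iT$ is independent of the earlier steps. Hence $\Ent(g_{nT})\geq n\kappa\,\ell_\mu(M,V)\log3$.
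\end{proof}

\begin{Prop}\label{prop:upper}
Let $\mu$ be a lift of $\nu$ with $\ell_\mu(M,V)=0$ for all finite-dimensional $V$. Then every submodule $N$ of finite codimension satisfies
$$
h(\nu)\leq\liminf_{T\to\infty}\frac1T\,\Ent\bigl(Z_T|_N\bigr).
$$
\end{Prop}
\begin{proof}
Let $\mu$ be supported in $B_k$, and let $D$ be a complement of $N$. Let $V$ be spanned by $D$ and the translation parts of the elements charged by $\nu$. Take $V^*$ from Lemma \ref{lem:transfer}, fix $T$, and put $U=\calR_{nT+1}V^*$. Both $g_{nT}(0)$ and $Z_{nT}D$ lie in $D\oplus U$. So, given $U$ and $Z_{nT}|_N$, there are at most $3^{(1+\dim D)(\dim D+\dim U)}$ possibilities for $g_{nT}$.
\par
Cut the increments into $n$ blocks of length $T$. Call a block \textit{active} if the span $\calR_{t+1}V^*$ grows during it. There are at most $\dim U$ active blocks. The pair $(U,Z_{nT}|_N)$ is determined by the restrictions of the block products to $N$, the set of active blocks, and the increments in the active blocks. Therefore
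$$
\Ent(g_{nT})\leq n\,\Ent(Z_T|_N)+n\log2+C\,(1+\E\dim U),
$$
with $C$ independent of $n$. Since $\E\dim U=o(n)$, we obtain $T\,h(\nu)\leq\Ent(Z_T|_N)+\log2$.
\end{proof}

\section{Slowing Down the Random Walk}\label{sec:slow}

In this section $X$ is a tower, $R\geq1$ and $Y=X\circ\Delta_R$. We identify $F\times Y$ with $X\times\T_R$, where $(x,\xi)g=(xg,\xi\beta(x,g))$. The next two lemmas show that $\beta(y,Z_n)$ moves on the time scale $R^2$.

\begin{Lemma}\label{lem:drift}
For $\mu\in\calP_k$ and $y\in Y$ we have $\limsup_n\frac1n\E|\beta(y,Z_n)|\leq16k^2/R^2$.
\end{Lemma}
\begin{proof}
The bound of Carne \cite{carne} and Varopoulos \cite{varopoulos} states that a symmetric Markov kernel satisfies $p^{(n)}(\xi,\xi')\leq2e^{-d^2/(2n)}$, where $d$ is the least number of steps needed to get from $\xi$ to $\xi'$. We apply it to the chain $(1,y)Z_n$ on $X\times\T_R$. One step moves the second coordinate by at most $k$. The event $|\beta(y,Z_n)|=l$ involves at most $2\cdot5^l|Y|$ states, whose second coordinates are at distance at least $R(l-2)$ from the start. For $l\geq\max(4,16k^2n/R^2)$ its probability is therefore at most
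$$
4\cdot5^l|Y|\exp\Bigl(-\frac{R^2l^2}{8k^2n}\Bigr)\leq4|Y|\,(5e^{-2})^l .
$$
As $5e^{-2}<1$, the claim follows.
\end{proof}

\begin{Lemma}\label{lem:return}
There is a constant $C_1=C_1(X,k)$, independent of $R$, such that for all $\mu\in\calQ_k$, $y\in Y^+$, $\gamma\in F$ and $n\geq0$,
$$
\Prob\bigl[\beta(y,Z_n)=\gamma\bigr]\leq|Y|\exp\bigl(-n/(C_1R^2)\bigr).
$$
\end{Lemma}
\begin{proof}
The set $\T_R^+=F_0\times\Delta_R^+$ is the subdivided $4$-regular tree. Orient it away from an end, and put the flow $(R+i)/(2R)$ on the $i$-th piece of every subdivided edge. This flow is at most $1$, and its divergence is at least $1/(2R)$ everywhere. For finitely supported $f$, summation by parts and the Cauchy--Schwarz inequality give $\|f\|^2/(2R)\leq\sqrt8\,\|\nabla f\|\,\|f\|$. That is,
\begin{equation}\label{eq:poincare}
\|f\|^2\leq32R^2\sum_{s\in\{a,b\}}\|f-f(\cdot\,s)\|^2 .
\end{equation}
Now let $f$ be finitely supported on $X^+\times\T_R^+$, and let $\Pi$ be the transition operator of the walk on this set. For $x\in X^+$ and $s\in\{a,b\}$, Lemma \ref{lem:tower} gives $g\in F_0$ with $xg=x$ and $\beta(x,g)=s$. Then
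$$
\sum_\xi\bigl(f(x,\xi)-f(x,\xi s)\bigr)^2\leq\|f-f(\cdot\,g)\|^2\leq|g|^2k\,\langle(I-\Pi)f,f\rangle .
$$
Applying (\ref{eq:poincare}) for each $x$, we get $\|f\|^2\leq CR^2\langle(I-\Pi)f,f\rangle$ with $C=C(X,k)$. Also $\Pi\geq(-1+2/k)I$, because $\mu(1)\geq1/k$. Hence $\|\Pi\|\leq1-1/(C_1R^2)$ for a suitable $C_1$. The event in question involves at most $|Y|$ states.
\end{proof}

\begin{Cor}\label{cor:good}
Fix $X$, $k$, $R$ and $r$. Uniformly in $\mu\in\calQ_k$ and $y\in Y^+$, the following hold with probability tending to $1$ as $n\to\infty$:
\begin{enumerate}
\item $|\beta(y,Z_n)|\geq n/(2C_1R^2)$;
\item $\beta(y,Z_u)$ and $\beta(y,Z_t)$ are at distance greater than $2r$ whenever $u\leq n$ and $t\geq u+\sqrt n$.
\end{enumerate}
\end{Cor}
\begin{proof}
Both follow from Lemma \ref{lem:return} by a union bound. For (1), use that $F_0$ has at most $2\cdot3^l$ elements of length at most $l$, and that $\log3<2$. For (2), use the Markov property at time $u$.
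\end{proof}

\section{A Length Function from Tensor Products}\label{sec:tensor}

Let $\zeta$ be a variable and $\calO=K[[\zeta^{-1}]]$. Define $\pi:F_0\to SL_2(K[\zeta])$ by
$$
\pi(a)=\begin{pmatrix}\zeta&-1\\1&0\end{pmatrix},\qquad \pi(b)=\sigma\pi(a)\sigma^{-1},\qquad\sigma=\begin{pmatrix}1&1\\1&-1\end{pmatrix}.
$$
For $s\in\{a^{\pm1},b^{\pm1}\}$, the coefficient of $\zeta$ in $\pi(s)$ is a projection of rank one, and its kernel is the image of the projection belonging to $s^{-1}$. The four images are distinct lines. So the product of these projections along a reduced word is non-zero, and $\pi(g)$ has degree exactly $|g|$. By the elementary divisor theorem,
\begin{equation}\label{eq:cartan}
\pi(g)\in GL_2(\calO)\,\mathrm{diag}\bigl(\zeta^{|g|},\zeta^{-|g|}\bigr)\,GL_2(\calO).
\end{equation}
\par
Make $\Z/m$ a frame as follows. The generator $c$ adds $1$, and $a,b$ act trivially. We set $\beta(0,s)=s$ for $s\in\{a,b\}$, and $\beta(i,s)=1$ for all other $i$ and $s\in S$. Write $g_i=\beta(i,g)\in F_0$. In terms of the free product $F_0*\langle c\rangle$, the element $g_i$ collects those $F_0$-blocks of $g$ which are preceded by a $c$-exponent sum of $-i$ modulo $m$. In particular, $\sum_i|g_i|\leq|g|$.
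\par
The tensor product over $K[\zeta]$ of $m$ copies of $K[\zeta]^2$ is a module under
$$
g\bigl(\otimes_i\,u_i\bigr)=\otimes_i\,\pi(g_i)\,u_{ig},
$$
where $ig$ denotes the action on $\Z/m$. Let $A=A_{m,q}$ be the direct sum of $q$ copies of this module. Thus $A=K[\zeta]^d$ with $d=q2^m$. Put $V_A=K^d$ and $L=\calO^d$, and define the length function
$$
\delta(g):=\dim\,(gL+L)/L .
$$
By (\ref{eq:cartan}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:delta}
\delta(g)=q\sum_{e\in\{\pm1\}^m}\Bigl(\sum_ie_i|g_i|\Bigr)_+\leq\frac d2\Bigl(\sum_i|g_i|^2\Bigr)^{1/2}.
\end{equation}
For $g\in F_0$ we have $g_0=g$ and $g_i=1$ otherwise, so that $\delta(g)=d|g|/2$.

\begin{Prop}\label{prop:gate}
The module $A$ has the following properties.
\begin{enumerate}
\item $\dim\,[1,g]V_A\geq d|g|/2$ for all $g\in F_0$.
\item Let $X$ be a tower, $Y=X\circ\Delta_R$ and $\mu\in\calP_k$. Then every finite-dimensional $V\subseteq A^Y$ satisfies
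$$
\ell_\mu(A^Y,V)\leq24k^2|X|\,\frac{d}{R\sqrt m}.
$$
\end{enumerate}
\end{Prop}
\begin{proof}
We have $L=V_A+\zeta^{-1}L$, and every letter maps $\zeta^{-1}L$ into $L$. By induction, $gL\subseteq L+[1,g]V_A$. This gives (1).
\par
For (2), fix $T$ and choose $p\geq0$ with $B_{kT}V\subseteq(\zeta^pL)^Y$. Then $\calR_{nT}V\subseteq\prod_yL_y$, where $L_y=\zeta^p\sum_{i<n}\beta(y,Z_{iT})L$. Here $L_y\supseteq L$, and
$$
\dim L_y/L\leq pd+\sum_{i<n}\delta\bigl(\beta(yZ_{iT},Z_{iT}^{-1}Z_{(i+1)T})\bigr).
$$
Since $A\cap L=V_A$, we have $\dim(A\cap L_y)\leq d+\dim L_y/L$. Summing over $y$ and letting $n\to\infty$ yields
\begin{equation}\label{eq:block}
\ell_\mu(A^Y,V)\leq\frac1T\sum_{y\in Y}\E\,\delta\bigl(\beta(y,Z_T)\bigr).
\end{equation}
By Lemma \ref{lem:tower}, $F$ is transitive on $Y\circ\Z/m$. So the walk on this finite set is irreducible, with uniform stationary law. By Kingman's subadditive ergodic theorem \cite{kingman}, the bounded quotients $|\beta(y,Z_T)_i|/T$ converge almost surely to a constant $\lambda$ which depends neither on $y$ nor on $i$. Lemma \ref{lem:drift} gives $m\lambda\leq16k^2/R^2$. Letting $T\to\infty$ in (\ref{eq:block}) and using (\ref{eq:delta}), we get $\ell_\mu(A^Y,V)\leq|Y|\,d\sqrt m\,\lambda/2$. It remains to note that $|Y|\leq3R|X|$.
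\end{proof}

\section{The Induction Step}\label{sec:step}

We now place a module from Section \ref{sec:tensor} behind a free module. This makes the rate of escape small for walks on $F$, and changes it very little for walks on $F_0$. For a free module $P$ with basis $e_1,\dots,e_p$ and $T\subseteq F$, let $P(T)$ be the span of the vectors $he_i$ with $h\in T$.

\begin{Prop}\label{prop:step}
Let $X$ be a tower, $P$ a free module of finite rank, $r\geq k\geq7$, $V=P(B_r)$ and $\eps>0$. Then there are $R\geq|X|/\eps$, a module $E$ and a homomorphism $\phi:P\to E$ such that:
\begin{enumerate}
\item $E$ has a submodule of finite codimension of the form $P'^{\Delta_R}$, with $P'$ free of finite rank;
\item $\ell_\mu\bigl(E^X,(\phi V)^X\bigr)\leq\eps$ for all $\mu\in\calP_k$;
\item $\ell_\mu\bigl(E^X,(\phi V)^X\bigr)\geq\ell_\mu(P^X,V^X)-\eps$ for all $\mu\in\calQ_k$.
\end{enumerate}
\end{Prop}
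\begin{proof}
\underline{Choice of the parameters.}
Let $\Theta=\dim V+|B_k|$, and let $C_1=C_1(X,k)$ be as in Lemma \ref{lem:return}. First choose $m$ with $24k^2|X|(8C_1\Theta+1)<\eps\sqrt m$. Next choose $R\geq\max(2^m,|X|/\eps)$. Then choose $q$ such that $d=q2^m$ satisfies
\begin{equation}\label{eq:parameters}
8C_1\Theta\leq d/R\leq8C_1\Theta+1 .
\end{equation}
Let $A=A_{m,q}$ and $Y=X\circ\Delta_R$. By Proposition \ref{prop:gate}, $\ell_\mu(A^Y,(B_rV_A)^Y)<\eps$ on $\calP_k$. The quotients in (\ref{eq:rate}) are continuous in $\mu$ and non-increasing in $n$. By compactness, one of them, say the $n_1$-th, is less than $\eps$ on all of $\calP_k$. Apply Lemma \ref{lem:trunc} to $(A,V_A)$ with $\rho=kn_1+r$. By (\ref{eq:induced}) this quotient is the same for $\hat A$, so
\begin{equation}\label{eq:small}
\ell_\mu\bigl(\hat A^Y,(B_r\hat V)^Y\bigr)<\eps\quad\textrm{for all }\mu\in\calP_k .
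\end{equation}
Put $Q=\hat A^{\Delta_R}$ and $V_Q=\hat V^{\Delta_R}$.
\par
Let $n$ be large, to be fixed below. Choose a finite quotient $\bar F$ of $F$ into which $B_{kn+2r}$ injects, and put $W=(K\bar F)^p$, where $p$ is the rank of $P$. We shall choose linear maps $\omega_s:W\to V_Q+sV_Q$. Let $E=W\oplus Q$ be the resulting module, and define $\phi(e_i)=(e_i,0)$. Then (1) holds by Lemma \ref{lem:trunc}.
\par
For $z\in F$ and $\alpha=\sum\alpha_{h,i}\,he_i\in P$, let $\Psi_z(\alpha)$ be $z$ times the $Q$-component of $\phi(z^{-1}\alpha)$. By (\ref{eq:ext}),
\begin{equation}\label{eq:psi}
\Psi_z(\alpha)=\sum_{h,i}\alpha_{h,i}\sum_{(g,gs)\subseteq[z,h]}\pm\,g\,\omega_s\bigl((gs)^{-1}h\,e_i\bigr).
\end{equation}
This vanishes for $\alpha\in\ker\phi$. If $T$ is a subtree containing $z$, then $\Psi_z(P(T))\subseteq TV_Q$. Since $r\geq k$, the sets $\beta(x,\calR_t)B_r$ are subtrees. Taking $z=1$ and using (\ref{eq:induced}), we get
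$$
\dim\calR_t(\phi V)^X\leq|X|\dim W+\dim\calR_t(B_r\hat V)^Y .
$$
So (2) follows from (\ref{eq:small}), for any choice of the $\omega_s$. It remains to arrange (3).
\par
\underline{Windows.}
Put $\Lambda=k\sqrt n+2r$. A \textit{window} is a sequence $1=\gamma_0,\gamma_1,\dots,\gamma_n=z$ in $F_0$, with steps in $B_k$, such that:
\begin{itemize}
\item[(W1)] the subtree $T^-=\{\gamma_0,\dots,\gamma_n\}B_r$ lies within distance $\Lambda$ of $[1,z]$;
\item[(W2)] $\sum_{x'\in\Delta_R}|\beta(x',z)|\geq n/(2C_1R)$.
\end{itemize}
For $x'\in\Delta_R$, let $w_{x'}$ be the vertex of $[1,\beta(x',z)]$ at distance $\lfloor|\beta(x',z)|/2\rfloor$ from $1$. Let $T_{x'}$ be the subtree of all $g$ with $w_{x'}\in[1,g]$, and put
$$
U_z=\prod_{x'\in\Delta_R}T_{x'}\hat V\subseteq Q .
$$
The space $[1,z]V_Q$ contains $\prod_{x'}[1,w_{x'}]\hat V$. The subtrees $[1,w_{x'}]$ and $T_{x'}$ have exactly one common vertex. Lemma \ref{lem:trunc}, Proposition \ref{prop:gate}(1), (W2) and (\ref{eq:parameters}) therefore give
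\begin{equation}\label{eq:capacity}
\dim\bigl([1,z]V_Q+U_z\bigr)/U_z\geq\frac d4\sum_{x'}|\beta(x',z)|-O(1)\geq\Theta n-O(1).
\end{equation}
Here and below, the implied constants do not depend on $n$, on $\bar F$ or on the window.
\par
\underline{Claim A:} For large $n$ the maps $\omega_s$ can be chosen such that $\Psi_z(\alpha)\notin U_z$ for every window and every $\alpha\in P(T^-)$ with a non-zero coefficient at some vertex of $B_r$.
\par
Choose the values of the $\omega_s$ on the standard basis of $W$ independently and uniformly in $V_Q+sV_Q$. Fix a window and such an $\alpha$. Since $T^-$ has diameter at most $kn+2r$, only the variables $\omega_s(\gamma e_i)$ with $\gamma\in B_{kn+2r}$ occur in (\ref{eq:psi}). These are independent for distinct $(s,\gamma,i)$. Define the \textit{depth} of such a variable as the distance from $\gamma$ to the edge $(s^{-1},1)$. In the term of (\ref{eq:psi}) indexed by $h$ and $(g,gs)$, the depth equals the distance from $h$ to that edge.
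\par
Group the terms of (\ref{eq:psi}) by edges. Within one edge, distinct pairs $(h,i)$ give distinct variables. By (W1), the edges outside $[1,z]$ only involve depths at most $\Lambda$. Let $1=\xi_0,\xi_1,\dots,\xi_l=z$ be the geodesic. The edge between $\xi_{u-1}$ and $\xi_u$ involves exactly those $h$ in the support of $\alpha$ which lie on the same side as $1$. Let $\lambda_u$ be the largest depth occurring there. Once such an $h$ exists, $\lambda_u$ is strictly increasing in $u$. For $u>r$ one exists, and $\lambda_u\geq u-1-r$.
\par
Put $u_0=\lceil\Lambda\rceil+r+2$ and let $u\geq u_0$. The variables of depth less than $\lambda_u$ determine the contributions of all edges outside $[1,z]$ and of all earlier edges of $[1,z]$. Conditionally on these variables, the $u$-th edge contributes a uniform element of $\xi_{u-1}V_Q+\xi_uV_Q$. Hence $\Psi_z(\alpha)$ is the sum of a uniform element of
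$$
U'=\sum_{u\geq u_0}\bigl(\xi_{u-1}V_Q+\xi_uV_Q\bigr)
$$
and an independent vector. The codimension of $U'$ in $[1,z]V_Q$ is $O(\sqrt n)$. By (\ref{eq:capacity}), the probability that $\Psi_z(\alpha)\in U_z$ is at most $3^{-\Theta n+O(\sqrt n)}$.
\par
There are at most $|B_k|^n\leq3^{(|B_k|-1)n}$ windows, and at most $3^{(n+1)\dim V}$ vectors $\alpha$ for each. The total probability of failure is thus at most $3^{-n+O(\sqrt n)}$. This proves Claim A, and we fix such maps $\omega_s$.
\par
Now let $\mu\in\calQ_k$, $x\in X^+$ and $\gamma_t=\beta(x,Z_t)$. Let $\mathcal G_x$ be the event that the conclusions of Corollary \ref{cor:good} hold for $x$ (the case $R=1$) and for all $y=(x,x')$ with $x'\in\Delta_R^+$.
\par
\underline{Claim B:} For large $n$, on $\mathcal G_x$, no element of $\ker\phi$ supported in $\{\gamma_t:t\geq0\}B_r$ has a non-zero coefficient at a vertex of $B_r$.
\par
We first check that $\gamma_0,\dots,\gamma_n$ is a window. Property (W2) follows from Corollary \ref{cor:good}(1), since $|\Delta_R^+|\geq R$. For (W1), let $t\leq n$ and let $w$ be the point of $[1,z]$ closest to $\gamma_t$. The path comes within distance $k$ of $w$ at a time in $[0,t]$, and again at a time in $[t,n]$. By Corollary \ref{cor:good}(2) these times differ by less than $\sqrt n$. So $\gamma_t$ is within distance $k\sqrt n+k$ of $w$, which gives (W1).
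\par
Let $T^+=\{\gamma_t:t\geq n\}B_r$. This is a subtree containing $z$, and it avoids $B_r$ by Corollary \ref{cor:good}(2). We show that $\beta(x',T^+)\subseteq T_{x'}$ for all $x'$. For $x'\in\Delta_R^0$ we have $T_{x'}=F$. For $x'\in\Delta_R^+$ put $y=(x,x')$. The path $\beta(y,Z_u)$ comes within distance $k$ of $w_{x'}$ at some time $u\leq n$, and
$$
n-u\geq\frac{|\beta(y,Z_n)|}{2k}-1\geq\sqrt n
$$
for large $n$. Therefore $\beta(y,Z_t)$ has distance greater than $r$ from $w_{x'}$ for all $t\geq n$. So the subtree $\beta(x',T^+)$ avoids $w_{x'}$. As it contains $\beta(x',z)$, it lies in $T_{x'}$. By (\ref{eq:induced}) we conclude that $T^+V_Q\subseteq U_z$.
\par
Write a kernel element as in the claim as $\alpha^-+\alpha^+$, with $\alpha^\pm\in P(T^\pm)$. Then $\Psi_z(\alpha^-)=-\Psi_z(\alpha^+)\in U_z$. By Claim A, $\alpha^-$ vanishes on $B_r$, and so does $\alpha^+$. This proves Claim B.
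\par
\underline{The loss.}
By (\ref{eq:loss}) and (\ref{eq:induced}), the loss in (3) equals
$$
\lim_{t\to\infty}\frac1t\sum_{x\in X}\E\dim\bigl(\ker\phi\cap P(\beta(x,\calR_t)B_r)\bigr).
$$
The terms with $x\in X^0$ are bounded in $t$. For $x\in X^+$, remove the times $u=0,1,\dots,t-1$ from the path one after the other. Removing $u$ lowers the dimension by at most $\dim V$. It does not lower it at all unless a kernel element supported in $\{\gamma_{u'}:u'\geq u\}B_r$ has a non-zero coefficient in $\gamma_uB_r$. By Claim B and the Markov property, this has probability at most $\max_{x\in X^+}\Prob[\mathcal G_x^c]$. Hence the loss is at most $|X|\dim V\max_x\Prob[\mathcal G_x^c]$. By Corollary \ref{cor:good}, this is less than $\eps$ on all of $\calQ_k$ once $n$ is large enough.
\end{proof}

\section{The Groups}\label{sec:groups}

At each stage of the construction we have to protect a larger class of walks on $F_0$. For this we need one more lemma.

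\begin{Lemma}\label{lem:positive}
Let $M$ be a module with a submodule $N$ of finite codimension which embeds in $P^X$, where $P$ is free and $X$ is a tower. Let $v\in M$ satisfy $\ell_{\mu_0}(M,Kv)>0$ for some $\mu_0\in\calQ_7$. Then there is $v'\in KF_0v$ such that $\inf_{\mu\in\calQ_k}\ell_\mu(M,Kv')>0$ for every $k$.
\end{Lemma}
\begin{proof}
Apply Lemma \ref{lem:transfer} to the $KF_0$-modules $KF_0v\cap N\subseteq KF_0v$. It gives a finite-dimensional $V^*\subseteq KF_0v\cap N$ with $\ell_{\mu_0}(N,V^*)>0$. On $P^{X^0}$ the group $F_0$ acts by permuting finitely many coordinates. So some $v'\in V^*$ has $v'(x)\neq0$ for some $x\in X^+$.
\par
Fix a vertex $\gamma$ in the support of $v'(x)$. The vector $(Z_tv')(x)=\beta(x,Z_t)v'(xZ_t)$ can have $\gamma$ in its support only if $\beta(x,Z_t)$ lies in a certain finite set. By Lemma \ref{lem:return} with $R=1$, there is $T$ such that for all $\mu\in\calQ_k$, with probability at least $1/2$, this happens for no $t\geq T$. In that case $v'$ is not in the span of the $Z_tv'$ with $t\geq T$. By stationarity of the increments, the vectors $Z_{iT}v'$, $i<n$, span a space of expected dimension at least $n/2$. Thus $\ell_\mu(M,Kv')\geq1/(2T)$.
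\end{proof}

\begin{Prop}\label{prop:module}
There is a module $M$ generated by a vector $v$ such that for every $k\geq7$:
\begin{enumerate}
\item $\ell_\mu(M,V)=0$ for all $\mu\in\calP_k$ and all finite-dimensional $V$;
\item for $\mu\in\calP_k$, the infimum of $\limsup_T\frac1T\Ent(Z_T|_N)$ over all submodules $N$ of finite codimension is zero;
\item there is $v_k\in KF_0v$ with $\ell_\mu(M,Kv_k)>0$ for all $\mu\in\calQ_k$.
\end{enumerate}
\end{Prop}
\begin{proof}
We construct modules $M_7,M_8,\dots$, each a quotient of the previous one, and denote vectors and their images by the same letter. Each $M_j$ will have a submodule $N_j$ of finite codimension which embeds in $P_j^{X_j}$, with $P_j$ free of finite rank and $X_j$ a tower. We start with $M_7=N_7=P_7=KF$, $X_7=\Delta_1$ and $v=v_7=1$. By the second paragraph of the proof of Lemma \ref{lem:positive}, there is $\eta_7>0$ with $\ell_\mu(M_7,Kv_7)\geq2\eta_7$ on $\calQ_7$.
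\par
Suppose that $M_j$, the vectors $v_7,\dots,v_j\in KF_0v$ and the numbers $\eta_7,\dots,\eta_j>0$ have been chosen. Let $V_j$ be spanned by $B_jv$ and $v_7,\dots,v_j$, and put $\eps_j=2^{-j}\min(1,\eta_7,\dots,\eta_j)$. Take $V_j^*\subseteq N_j$ from Lemma \ref{lem:transfer} with $k=j$, and choose $r\geq j$ with $V_j^*\subseteq P_j(B_r)^{X_j}$. Proposition \ref{prop:step}, applied to $X_j,P_j,r,j,\eps_j$, gives $R_j$, $E$, $\phi$ and $P'$. Set
$$
J=N_j\cap\ker\phi^{X_j},\qquad M_{j+1}=M_j/J,\qquad X_{j+1}=X_j\circ\Delta_{R_j},\qquad P_{j+1}=P' .
$$
The module $N_j/J$ embeds in $E^{X_j}$. Let $N_{j+1}$ be its intersection with $P_{j+1}^{X_{j+1}}$, which has finite codimension in $M_{j+1}$. By Lemma \ref{lem:transfer} and Proposition \ref{prop:step},
\begin{align}
\ell_\mu(M_{j+1},V_j)&\leq\eps_j&&\textrm{for }\mu\in\calP_j,\label{eq:kill}\\
\ell_\mu(M_{j+1},Kv_i)&\geq\ell_\mu(M_j,Kv_i)-\eps_j&&\textrm{for }\mu\in\calQ_j,\ i\leq j.\label{eq:keep}
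\end{align}
In particular, $\ell_\mu(M_{j+1},Kv)\geq\eta_7$ on $\calQ_7$. So Lemma \ref{lem:positive} gives $v_{j+1}\in KF_0v$ and $\eta_{j+1}>0$ with $\ell_\mu(M_{j+1},Kv_{j+1})\geq2\eta_{j+1}$ on $\calQ_{j+1}$. This completes the recursion.
\par
Let $M$ be the quotient of $KF$ by the union of the kernels of the maps $KF\to M_j$. For fixed $n$ and $V$, the value of $\E\dim\calR_nV$ in $M$ equals its value in $M_j$ for all large $j$. Exchanging two infima, we get $\ell_\mu(M,V)=\inf_j\ell_\mu(M_j,V)$. Every finite-dimensional subspace of $M$ lies in $V_j$ for all large $j$, so (\ref{eq:kill}) gives (1). Summing (\ref{eq:keep}) gives $\ell_\mu(M,Kv_k)\geq\eta_k$ on $\calQ_k$, which is (3).
\par
For (2), let $N$ be the image of $N_{j+1}$ in $M$. It is a subquotient of $P_{j+1}^{X_{j+1}}$. Hence $Z_T|_N$ is determined by the pairs $(yZ_T,\beta(y,Z_T))$ with $y\in X_{j+1}$. Every $F$-valued random variable $\gamma$ satisfies $\Ent(\gamma)\leq3\,\E|\gamma|+1$, as one sees by comparing its law with the weights $10^{-|g|}$. By Lemma \ref{lem:drift},
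$$
\limsup_{T\to\infty}\frac1T\Ent(Z_T|_N)\leq3|X_{j+1}|\frac{16k^2}{R_j^2}\leq144k^2\frac{|X_j|}{R_j}\leq144k^2\eps_j .
$$
This tends to zero as $j\to\infty$.
\end{proof}

Let $\tau$ be the translation of $M$ by $v$. We define two groups of affine maps of $M$:
$$
G=\langle a,b,c,\tau\rangle,\qquad H=\langle a,b,\tau\rangle .
$$

\begin{Th}\label{thm:main}
Every admissible measure on $G$ has asymptotic entropy zero. Every admissible measure on the subgroup $H$ has positive asymptotic entropy. In particular, the Liouville property is not inherited by finitely generated subgroups.
\end{Th}
\begin{proof}
Let $\nu$ be admissible on $G$ or on $H$. For large $n_0$, the measure $\nu'=(\frac12\delta_{\mathrm{id}}+\frac12\nu)^{*n_0}$ charges the identity and all the listed generators of the group. Every $\nu$-harmonic function is $\nu'$-harmonic. Conditioning on the number of non-lazy steps gives $h(\nu')\leq n_0h(\nu)$. In view of the entropy criterion, it is therefore enough to prove both statements for $\nu'$.
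\par
Distribute the mass of each element charged by $\nu'$ over finitely many preimages of its linear part, taken in $F$ in the case of $G$ and in $F_0$ in the case of $H$. We can do this compatibly with inversion, and so that $1$ and all free generators of $F$, respectively $F_0$, receive positive mass. This gives a lift $\mu$ of $\nu'$ which lies in $\calP_k$, respectively $\calQ_k$, for some $k$.
\par
In the case of $G$, Proposition \ref{prop:upper} and parts (1) and (2) of Proposition \ref{prop:module} give $h(\nu')=0$. The group $H$ contains the translations by all vectors of $KF_0v$. So in the case of $H$, some power of $\nu'$ charges the three translations by vectors of $Kv_k$. Proposition \ref{prop:lower} and part (3) of Proposition \ref{prop:module} give $h(\nu')>0$.
\end{proof}

Varopoulos \cite{varopoulos} proved that an admissible measure has positive entropy if and only if its rate of escape in the word metric is positive. We obtain:

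\begin{Cor}\label{cor:speed}
Simple random walk has zero speed on every Cayley graph of $G$, and positive speed on every Cayley graph of its subgroup $H$.
\end{Cor}

\textit{Remarks:}
\begin{enumerate}
\item The theorem applies to admissible measures on $G$ which put arbitrarily little mass outside $H$. The mass of $c$ affects how quickly the blocks spread over the $m$ tensor factors, but not their limiting equidistribution.
\item The group $G$ is amenable, because it carries an admissible Liouville measure. Hence $H$ is amenable as well.
\item Symmetry and finiteness of the support are used in Section \ref{sec:slow}, and we make no claim for other measures. We also do not know whether there is an example in which $G$ is finitely presented.
\end{enumerate}

\end{document}
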